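\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\wideC}{\widehat{\CC}}
\newcommand{\cD}{\overline{\DD}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The inverse problem for counting functions]
{A Solution to the Inverse Problem for Nevanlinna's Counting Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_f$ denote the Nevanlinna counting function of a meromorphic function $f$ in the unit disk $\DD$ with $f(0)=0$. We determine all functions that occur as $N_f$. Apart from the logarithmic pole at the origin, they are the nonnegative lower semicontinuous functions on the sphere that agree, outside a polar set, with a subharmonic function or with $+\infty$. The prescribed values are attained at every point, and $f$ can be chosen locally univalent. In particular, every $F_\sigma$ subset of $\DD$ of capacity zero is the exceptional set of an inner function, which answers a question of McLaughlin and Piranian. We also characterize the boundary distributions of bounded analytic functions, a problem studied by Sundberg and Bishop.
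\end{abstract}

\maketitle

\section{Introduction}

Let $\DD$ be the unit disk, and let $m$ be normalized arc length on $\TT=\partial\DD$. The \emph{Nevanlinna counting function} of a nonconstant meromorphic function $f$ in $\DD$ with $f(0)=0$ is
\[
N_f(a)=\sum_{f(z)=a}\log\frac1{|z|},\qquad a\in\wideC\setminus\{0\},
\]
where roots are counted with multiplicity. As in Jensen's formula, we put
\[
N_f(0)=\log|c|+\sum_{f(z)=0,\ z\neq0}\log\frac1{|z|},
\]
where $c$ is the first nonzero Taylor coefficient of $f$ at the origin.

For bounded $f$, the counting function determines the \emph{boundary distribution} $f_*m$, the image of $m$ under the radial limits of $f$. For a nonconstant inner function $\theta$, it also determines the \emph{exceptional set}. This is the set of $a\in\DD$ for which $\theta_a=(\theta-a)/(1-\overline a\theta)$ is not a Blaschke product. We study the following inverse problem and two of its special cases.

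\begin{ques}\label{ques:inverse}
Which functions on $\wideC$ are counting functions? In particular:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item \textup{(McLaughlin and Piranian \cite{MP76}; see also \cite{Ros08})} Is every $F_\sigma$ subset of $\DD$ of logarithmic capacity zero the exceptional set of an inner function?
\item \textup{(Sundberg \cite{Sun03})} Which measures are boundary distributions of bounded analytic functions?
\end{enumerate}
\end{ques}

The earlier work closest to Question~\ref{ques:inverse} is the following.

\begin{itemize}
\item In 1925, Littlewood \cite{Lit25} proved that $N_f(a)\leq\log(1/|a|)$ for $0<|a|<1$ when $f$ maps $\DD$ into itself.

\item In 1935, Frostman \cite{Fro35} proved that the exceptional set of an inner function has capacity zero. Universal covering maps show that an inner function can omit any relatively closed set of capacity zero. For functions that are not of bounded type, Frostman and Nevanlinna showed that $N_f=+\infty$ outside a set of capacity zero; see \cite{Nev70}. Rudin \cite{Rud67} later extended Frostman's theorem beyond inner functions.

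\item In 1976, McLaughlin and Piranian \cite{MP76} showed that the exceptional set is of type $F_\sigma$ and raised part (a).

\item In the early 1990s, Bu and Schachermayer \cite{BS92} and Poletsky \cite{Pol93} showed that Jensen measures are weak limits of boundary distributions of analytic disks. These approximation theorems do not say which measures are attained.

\item In 2003, Sundberg \cite{Sun03} took up part (b) and obtained necessary conditions and existence results. Bishop \cite{Bis05} determined the rotation-invariant boundary distributions. Both used their constructions to disprove Rudin's conjecture on functions with orthogonal powers.

\item In 2026, He and Zhang \cite{HZ26} used finite Farey refinements and a diagonal argument with Green functions to construct a meromorphic function on $\CC$ that omits three values in a half-plane and is not of bounded type there. Tang et al.\ \cite{TCH26} independently gave an example whose counting function in the half-plane is infinite at every other value.
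\end{itemize}

To our knowledge, neither part has been answered in general. We answer Question~\ref{ques:inverse} completely by adapting the method of He and Zhang so that it prescribes the counting function at every point.

One convention is needed at the origin. By a \emph{marked function} we mean a function $N\colon\wideC\to(-\infty,+\infty]$ whose local properties at $0$ are tested on
\[
\wt N(a)=N(a)+\log\min\{|a|,1\}\quad(a\neq0),\qquad \wt N(0)=N(0).
\]
Thus $N$ is continuous, semicontinuous, or bounded if $\wt N$ is. It is harmonic or subharmonic if $N$ is so away from $0$ and $\wt N$ is so near $0$. Counting functions are always regarded as marked. The difference of two finite marked functions is an ordinary function.

\begin{thm}\label{thm:main}
Let $N$ be a marked function with $N(a)\geq0$ for $a\neq0$. There is a nonconstant meromorphic function $F$ in $\DD$ with $F(0)=0$ and
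\[
N_F(a)=N(a)\qquad\text{for every }a\in\wideC
\]
if and only if $N$ is lower semicontinuous and one of the following holds:
\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=2.4em]
\item $N$ agrees outside a polar set with a subharmonic marked function;
\item $N=+\infty$ outside a polar set.
\end{enumerate}
The function $F$ can be chosen locally univalent. It is of bounded type in case \textup{(A)} and is not of bounded type in case \textup{(B)}.
\end{thm}

For an inner function $\theta$, let $\sigma_\theta(a)$ be the total mass of the singular measure in the canonical factorization of $\theta_a$. The exceptional set is $\{\sigma_\theta>0\}$. These masses can be prescribed along with the set.

\begin{cor}\label{cor:inner}
A function $\sigma\colon\DD\to[0,\infty)$ equals $\sigma_\theta$ for some inner function $\theta$ with $\theta(0)=0$ if and only if $\sigma$ is upper semicontinuous, vanishes outside a polar set, and satisfies $\sigma(a)\leq\log(1/|a|)$ for $a\neq0$.

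In particular, a set $E\subset\DD$ is the exceptional set of a nonconstant inner function if and only if it is an $F_\sigma$ set of capacity zero.
\end{cor}

\begin{cor}\label{cor:measure}
Let $\mu$ be a compactly supported probability measure on $\CC$, and put $U(a)=\int\log|w-a|\dd\mu(w)$. There is a nonconstant $f\in H^\infty(\DD)$ with $f(0)=0$ and $f_*m=\mu$ if and only if
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $U(a)\geq\log|a|$ for all $a\neq0$;
\item $U$ is bounded below near $0$;
\item the points of discontinuity of $U$ form a polar set.
\end{enumerate}
\end{cor}

\medskip
\noindent\textbf{Sketch of the construction.}
We build the Riemann surface of $F$ as an increasing union of bordered disks spread over the sphere. Suppose that $f$ is the current stage and that $B$ is a disk in the target. We cut the part of the border lying over $B$ into short edges. Across each edge we attach the infinite Farey refinement of that edge, projected to $B$ by the modular function. The new surface has no border over $B$, so its counting function is harmonic there, except at finitely many vertices.

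An estimate of Green energy shows that attachments along short edges barely change the Green function of the old surface. A separate argument shows that the loss at the vertices is small. Hence the new counting function is uniformly close to the Poisson modification of $N_f$ in $B$, and monotone convergence lets us stop after a finite part of the refinement. A diagonal procedure then applies this operation in every way that keeps the counting function below $N$. Perron's method identifies the limit with $N$, first outside a polar set and then everywhere.

Three steps are taken from \cite{HZ26}: enlarging a domain across boundary edges by Farey refinement, passing from the infinite refinement to a finite one through monotone convergence of Green functions, and arranging a diagonal sequence in which earlier gains persist. That paper needs only lower bounds. The additional work here is to obtain matching upper bounds and to control every individual value. Pasting sheets under control of harmonic measure goes back to Stephenson \cite{Ste88} and Bishop \cite{Bis93}, and it also underlies \cite{Sun03,Bis05}. The sweeping argument in Section~\ref{sec:limit} is Poincar\'e's.

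\medskip
\noindent\textbf{Notation.}
We write $f_r(z)=f(rz)$. The abbreviation q.e.\ means outside a polar set, that is, outside a set of logarithmic capacity zero. The upper semicontinuous regularization of $v$ is $v^*$.

A \emph{disk} is an open round disk on the sphere whose boundary circle does not pass through $0$. If $v$ is a continuous marked function and $B$ is a disk, then $P_Bv$ is the continuous marked function that equals $v$ outside $B$ and is harmonic in $B$. The operator $P_B$ is monotone and does not increase uniform distances. If $v$ is subharmonic, then so is $P_Bv$, and $P_Bv\geq v$.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:counting} proves that the conditions of Theorem~\ref{thm:main} are necessary. Section~\ref{sec:lambda} contains an energy inequality for the modular function, and Section~\ref{sec:farey} uses it to realize Poisson modifications by Farey refinements. The function $F$ is constructed in Section~\ref{sec:diagonal}, and its counting function is identified in Section~\ref{sec:limit}. The theorem and its corollaries are deduced in Section~\ref{sec:proof}. Section~\ref{sec:remarks} gives a further consequence and an example.

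\section{Counting functions and Green energy}\label{sec:counting}

We use the following standard facts; see \cite[Chapters~2--4]{Ran95}.
\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=3em]
\item If subharmonic functions increase to a function $v$ that is locally bounded above, then $v^*$ is subharmonic and $v^*=v$ q.e.
\item Closed polar sets are removable for bounded harmonic functions.
\item Let $\Omega\subset\wideC$ be a domain with nonpolar complement. If $w$ is subharmonic and bounded above in $\Omega$, and $\limsup w\leq0$ at q.e.\ boundary point, then $w\leq0$.
\item A polar set has area zero and misses almost every circle with a given center. Subharmonic functions that agree almost everywhere are equal.
\end{enumerate}

\begin{lem}\label{lem:finite}
Let $f$ be nonconstant and meromorphic near $\cD$, with $f(0)=0$. Then $N_f$ is continuous and subharmonic on $\wideC$, and it is harmonic outside $f(\TT)$.
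\end{lem}

\begin{proof}
The roots of $f=a$ depend continuously on $a$, and a root on $\TT$ has weight zero. If $f(z)=cz^k+\cdots$ with $c\neq0$, then the product of the $k$ small roots has modulus $(1+o(1))|a/c|$ as $a\to0$. This proves continuity. Jensen's formula gives
\begin{equation}\label{eq:jensen}
N_f(a)+\log|a|=\int_\TT\log|f-a|\dd m+N_f(\infty),\qquad a\in\CC,
\end{equation}
where the left side means $N_f(0)$ at $a=0$. The other assertions follow in $\CC$. Near $\infty$, apply the same formula to $f/(1-f)$.
\end{proof}

The next proposition is classical. We include the proof because we also apply it to the function that we construct.

\begin{prop}\label{prop:necessary}
Let $f$ be nonconstant and meromorphic in $\DD$, with $f(0)=0$. Then $N_f$ is lower semicontinuous, and one of the following holds:
\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=2.4em]
\item $N_f$ is bounded, $N_f^*$ is subharmonic, $N_f^*=N_f$ q.e., and $f$ is of bounded type;
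\item $N_f=+\infty$ q.e., and $f$ is not of bounded type.
\end{enumerate}
\end{prop}

\begin{proof}
We have $N_{f_r}\uparrow N_f$ as $r\uparrow1$, so $N_f$ is lower semicontinuous and bounded below. Suppose that it is finite on a nonpolar set. Its sublevel sets are closed, so $N_f\leq M$ on some nonpolar compact set $K\subset\wideC\setminus\{0\}$. Let $G$ be the Green function of $\wideC\setminus K$ with pole at $0$, taken to be zero outside the component containing $0$. The maximum principle gives $N_{f_r}\leq M+G$. Thus $N_f$ is bounded, and (P1) applies.

Finally, a change of variables expresses the Green energy of $f$ as
\[
\int_\DD\log\frac1{|z|}\,\frac{|f'(z)|^2}{(1+|f(z)|^2)^2}\dd A(z)
=\int_\CC\frac{N_f(a)}{(1+|a|^2)^2}\dd A(a).
\]
By the Ahlfors--Shimizu criterion \cite{Nev70}, this is finite exactly when $f$ is of bounded type.
\end{proof}

A \emph{piece} is a function $f$ that is meromorphic and locally univalent near $\cD$, with $f(0)=0$. We say that $g$ \emph{extends $f$ with loss at most $\tau$} if $f=g\circ\iota$ in $\DD$ for a univalent map $\iota\colon\DD\to\DD$ with $\iota(0)=0$ and $|\iota'(0)|\geq e^{-\tau}$. In this case $N_f\leq N_g$ by the Schwarz lemma. Losses add under successive extensions.

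\begin{lem}\label{lem:near-identity}
For every $\varepsilon>0$ there is $\tau>0$ with the following property. If $\iota\colon\DD\to\DD$ is univalent, $\iota(0)=0$, and $|\iota'(0)|\geq e^{-\tau}$, then $\iota(\DD)\supset\{|w|<e^{-\varepsilon}\}$ and
\[
e^{-\varepsilon}|z|\leq|\iota(z)|\leq|z|,\qquad z\in\DD.
\]
\end{lem}

\begin{proof}
Any sequence of such maps with $|\iota'(0)|\to1$ has a subsequence converging locally uniformly to a rotation. Rouch\'e's theorem gives the inclusion. For the inequalities, apply the Schwarz lemma to $\iota$ and to $\iota^{-1}$ on $\{|w|<e^{-\varepsilon}\}$. The lower bound is trivial when $|\iota(z)|\geq e^{-\varepsilon}$.
\end{proof}

\section{The modular lambda function}\label{sec:lambda}

Let $\HH$ be the upper half-plane, and put
\[
\Gamma=\{is:s>0\},\qquad Q=\{\tau\in\HH:\operatorname{Re}\tau>0\}.
\]
The geodesic $\Gamma$ is an edge of the Farey tessellation. The quadrant $Q$ is filled by the Farey triangles on one side of $\Gamma$, so it is the infinite refinement of that edge. We need three properties of the modular function $\lambda$; see \cite[Chapter~7, Sections~3.4--3.5]{Ahl79}.
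\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $\lambda\colon\HH\to\CC\setminus\{0,1\}$ is a universal covering.
\item $\lambda$ maps $\Gamma$ homeomorphically onto $(0,1)$, and it maps the side of $\Gamma$ facing $Q$ to the upper side of $(0,1)$.
\item $\lambda$ is a power series in $e^{\pi i\tau}$ without constant term, and $\lambda(-1/\tau)=1-\lambda(\tau)$.
\end{enumerate}

The following inequality says that a function which is large on the edge must spend energy inside the refinement.

\begin{lem}\label{lem:trace}
There is an absolute constant $C_0$ such that
\[
\int_0^\infty u(is)\,|\lambda'(is)|\dd s\leq C_0\Bigl(\int_Q|\nabla u|^2\dd A\Bigr)^{1/2}
\]
for every Lipschitz function $u\geq0$ with compact support in $Q\cup\Gamma$.
\end{lem}

\begin{proof}
Since $u$ vanishes near the positive real axis,
\[
u(is)^2\leq\frac\pi2\int_0^{\pi/2}|\partial_\varphi u(se^{i\varphi})|^2\dd\varphi
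\]
for almost every $s$. Integrating against $\mathrm{d}s/s$ gives
\[
\int_0^\infty u(is)^2\,\frac{\mathrm{d}s}{s}\leq\frac\pi2\int_Q|\nabla u|^2\dd A.
\]
By (iii), the integral of $s|\lambda'(is)|^2$ over $(1,\infty)$ is finite and equals the integral over $(0,1)$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Farey refinements}\label{sec:farey}

Fix a piece $f$ and a disk $B$ with $f(\TT)\not\subset\partial B$. By analyticity, $\TT\cap f^{-1}(B)$ is a finite union of open arcs or is all of $\TT$. Given a small $\ell>0$, remove finitely many points, none of them a zero of $f$, to divide this set into open arcs $I_1,\dots,I_k$ of lengths $|I_j|\leq\ell$. The case $k=0$ is allowed. Let $V$ be the finite set of images of their endpoints. Then $0\notin V$.

To describe the attachments, use a M\"obius coordinate on the target in which $B$ is bounded. Orient $\TT$ counterclockwise, and let $p_j,q_j$ be the initial and terminal points of $f(I_j)$. They are distinct for small $\ell$. Let $A_j$ be the complex affine map with $A_j(p_j)=1$ and $A_j(q_j)=0$.

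Because $f$ is locally univalent, the derivative of $A_j\circ f$ with respect to arc length on $I_j$ is $-(1+o(1))/|I_j|$, uniformly as $\ell\to0$. Hence, for small $\ell$, the arc $A_j(f(I_j))$ is a graph $\{x+i\phi_j(x):0<x<1\}$ with $|\phi_j'|\leq1$. The side corresponding to $\DD$ lies below the graph, and
\begin{equation}\label{eq:arclength}
|\mathrm{d}\zeta|\leq2|I_j|\,|\mathrm{d}x|\qquad\text{on }I_j.
\end{equation}
Extend $\phi_j$ by zero. The shear $s_j(x+iy)=x+i(y+\phi_j(x))$ is bi-Lipschitz and $3$-quasiconformal, and it fixes $0$ and $1$. Thus
\[
\Lambda_j=A_j^{-1}\circ s_j\circ\lambda\colon\HH\longrightarrow\CC\setminus\{p_j,q_j\}
\]
is a topological universal covering that maps $\Gamma$ onto $f(I_j)$.

Let $Y_j$ be the component of $\Lambda_j^{-1}(B)$ containing $\Gamma$. It covers $B\setminus\{p_j,q_j\}$. It is simply connected, because the fundamental group of $B\setminus\{p_j,q_j\}$ injects into that of $\CC\setminus\{p_j,q_j\}$. Since $\Gamma$ is a crosscut of $Y_j$, the set $H_j=Y_j\cap Q$ is a simply connected domain.

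Take disjoint copies of the $H_j$, and attach $H_j$ to $\DD$ by identifying each point of $\Gamma$ with the point of $I_j$ that has the same image. The result is a simply connected open surface
\[
X=\DD\cup\bigcup_{j=1}^k(I_j\cup H_j).
\]
Define $\Pi\colon X\to\wideC$ to be $f$ on $\DD$ and on the arcs $I_j$, and $\Lambda_j$ on $H_j$. The two sides of $I_j$ project to opposite sides of $f(I_j)$, so $\Pi$ is a local homeomorphism. We give $X$ the complex structure that makes $\Pi$ holomorphic.

\begin{lem}\label{lem:radius}
There is an absolute constant $C_1$ such that, for all small $\ell$, some conformal map $\Psi\colon X\to\DD$ satisfies $\Psi(0)=0$ and $\Psi'(0)\geq e^{-C_1\ell}$.
\end{lem}

\begin{proof}
By uniformization, there is a conformal map $\Phi$ of $X$ onto $\{|w|<\rho\}$, where $0<\rho\leq\infty$, with $\Phi(0)=0$ and $\Phi'(0)=1$. It suffices to prove that $\log t\leq C_1\ell$ whenever $1\leq t<\rho$.

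The function $u=\log^+(t/|\Phi|)$ has compact support in $X$. It therefore extends continuously by zero to $\TT\setminus\bigcup I_j$. Put
\[
M=\int_\TT u\dd m,\qquad \mathcal E_j=\int_{H_j}|\nabla u|^2\dd A,\qquad \mathcal E=\sum_j\mathcal E_j.
\]
The energy of $u$ on $X\setminus\{|z|\leq\delta\}$ is $2\pi\log(t/\delta)+o(1)$ as $\delta\to0$. The mean of $u$ on $\{|z|=\delta\}$ is $\log(t/\delta)$ for small $\delta$. Applying the Cauchy--Schwarz inequality along radii gives
\[
\int_{\delta<|z|<1}|\nabla u|^2\dd A
\geq2\pi\frac{(\log(t/\delta)-M)^2}{\log(1/\delta)}
\geq2\pi\Bigl(\log\frac1\delta+2\log t-2M\Bigr).
\]
Subtracting and letting $\delta\to0$, we obtain
\begin{equation}\label{eq:energy}
0\leq\mathcal E\leq2\pi(2M-\log t)\leq4\pi M.
\end{equation}

Now extend $u|_{H_j}$ by zero to $Q$. Its energy in the standard structure of $Q$ is at most $3\mathcal E_j$, since $s_j$ is $3$-quasiconformal. On the edge we have $x=\lambda(is)$. Hence \eqref{eq:arclength} and Lemma~\ref{lem:trace} give
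\[
\int_{I_j}u\,|\mathrm{d}\zeta|\leq2\sqrt3\,C_0\,|I_j|\,\mathcal E_j^{1/2}.
\]
Since $\sum|I_j|^2\leq2\pi\ell$, summation and \eqref{eq:energy} yield
\[
M\leq C(\ell\mathcal E)^{1/2}\leq C(4\pi\ell M)^{1/2}
\]
with an absolute constant $C$. Thus $M\leq4\pi C^2\ell$. Finally, $\log t\leq2M$ by \eqref{eq:energy}.
\end{proof}

Put $g=\Pi\circ\Psi^{-1}$. This function is locally univalent in $\DD$ and extends $f$ with loss at most $C_1\ell$. Let $u=\log(1/|\Psi|)$ be the Green function of $X$ with pole at $0$. By Lemmas~\ref{lem:near-identity} and~\ref{lem:radius},
\[
0\leq u(z)-\log\frac1{|z|}\leq\varepsilon,\qquad z\in\DD,
\]
where $\varepsilon=\varepsilon(\ell)\to0$ as $\ell\to0$. Define the ordinary functions
\[
S_j(a)=\sum_{x\in I_j\cup H_j,\ \Pi(x)=a}u(x),\qquad S=\sum_jS_j.
\]
They vanish outside $B$. If $d$ bounds the number of roots of $f=a$ in $\cD$ for all $a$, then
\begin{equation}\label{eq:split}
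N_f+S\leq N_g\leq N_f+S+d\varepsilon.
\end{equation}
This also holds at $a=0$, because $\log|g'(0)|-\log|f'(0)|$ is the value of $u(z)-\log(1/|z|)$ at the origin.

\begin{lem}\label{lem:off-vertices}
We have $N_g\leq P_BN_f+d\varepsilon$ on $\wideC$, and $N_g\geq P_BN_f$ on $\wideC\setminus V$. Each $S_j$ is harmonic in $B\setminus f(\overline{I_j})$.
\end{lem}

\begin{proof}
Outside $B$, both inequalities follow from \eqref{eq:split}. For $r<1$, the function $N_{g_r}$ is continuous and subharmonic, and it is at most $N_f+d\varepsilon$ on $\partial B$. The maximum principle gives $N_{g_r}\leq P_BN_f+d\varepsilon$ in $B$. Letting $r\uparrow1$ proves the upper bound.

Next, $\Pi$ is a covering over $B\setminus V$. Indeed, let $a\in B\setminus V$. The finitely many roots of $f=a$ in $\cD$ lie in $\DD$ or on the open arcs $I_j$, so they are interior points of $X$. Each lies on a full sheet over a small disk about $a$. If this disk is small enough, every other point above it lies on a sheet of some $Y_j$ that misses $\Gamma$, and that sheet is contained in $H_j$.

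Locally on $B\setminus V$, the function $N_g$ is therefore a sum of positive harmonic functions, with one marked term near $0$. The sum is bounded, so it is harmonic by Harnack's theorem. By (P2), it extends harmonically across $V\cap B$. The extension majorizes $N_f$, and hence it majorizes $P_BN_f$.

The same argument, applied to the sheets contained in $H_j$, proves the assertion about $S_j$.
\end{proof}

The surface $H_j$ omits $p_j$ and $q_j$, so the lower bound may fail on $V$. We cannot ignore this finite set, since Theorem~\ref{thm:main} prescribes every value. The next lemma shows that the error there is small.

\begin{lem}\label{lem:vertices}
As $\ell\to0$, we have $N_g\to P_BN_f$ uniformly on $\wideC$.
\end{lem}

\begin{proof}
Put $W=P_BN_f-N_f$. This function is continuous on $\overline B$, zero on $\partial B$, superharmonic in $B$, and harmonic off $f(\TT)$. It is thus the Green potential in $B$ of a positive measure $\nu$ carried by $f(\TT)$. By \eqref{eq:split} and Lemma~\ref{lem:off-vertices},
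\begin{equation}\label{eq:S-bounds}
0\leq S\leq W+d\varepsilon\ \text{ on }B,\qquad S\geq W-d\varepsilon\ \text{ on }B\setminus V.
\end{equation}
If the lemma fails, there are $\eta>0$, a sequence of subdivisions with $\ell\to0$, and points $a_\ell\in B$ converging to some $a\in\overline B$, such that
\begin{equation}\label{eq:bad}
S(a_\ell)<W(a_\ell)-\eta.
\end{equation}
Then $W(a)\geq\eta$, so $a\in B$.

Since $W(a)$ is finite, we can choose a small disk $D\Subset B$ centered at $a$ such that the Green potential $W_D$ of $\nu|_D$ in $B$ satisfies $W_D(a)<\eta$. We may also assume that $f(\TT)\cap\partial D$ is finite.

Write $S=S'+S''$, where $S'$ is the sum of those $S_j$ for which $f(\overline{I_j})$ meets $D$. By \eqref{eq:S-bounds}, along a subsequence $S'$ and $S''$ have weak-star limits $s',s''\geq0$ in $L^\infty(B)$, and $s'+s''=W$. The functions $S''$ are harmonic in $D$, so they converge locally uniformly there and $s''$ is harmonic in $D$. The diameters of the arcs tend to zero, so $s'$ is harmonic in $B\setminus(f(\TT)\cap\overline D)$.

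The function $s'-W_D$ is therefore harmonic off $f(\TT)\cap\overline D$. It is also harmonic in $D$, where it equals $(W-W_D)-s''$. Thus it is harmonic outside the finite set $f(\TT)\cap\partial D$. Moreover, $|s'-W_D|\leq W$. By (P2) and the maximum principle, $s'=W_D$. Consequently,
\[
\liminf S(a_\ell)\geq\lim S''(a_\ell)=W(a)-W_D(a)>W(a)-\eta,
\]
which contradicts \eqref{eq:bad}.
\end{proof}

We can now replace the infinite refinement by a finite one.

\begin{prop}\label{prop:refinement}
Let $f$ be a piece, let $B_1,\dots,B_n$ be disks, and let $\eta>0$. There is a piece $f_1$ that extends $f$ with loss at most $\eta$ and satisfies
\[
|N_{f_1}-P_{B_n}\cdots P_{B_1}N_f|\leq\eta\qquad\text{on }\wideC.
\]
Moreover, $f_1(\cD)$ lies in the spherical $\eta$-neighborhood of $f(\cD)\cup B_1\cup\dots\cup B_n$.
\end{prop}

\begin{proof}
Losses add, and the operators $P_B$ do not increase uniform distances. By induction, it suffices to treat one disk $B$.

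As $R\downarrow1$, Dini's theorem gives $N_{f_R}\to N_f$ uniformly. Choose $R>1$ so close to $1$ that $f_R$ is a piece, $\log R<\eta/2$, $|N_{f_R}-N_f|<\eta/3$, and $f_R(\cD)$ lies in the $\eta$-neighborhood of $f(\cD)$. Since $f$ is an open map, we can also arrange that $f_R(\TT)\not\subset\partial B$.

Apply the preceding construction to $f_R$. For small $\ell$, we obtain a function $g$ that extends $f_R$ with loss less than $\eta/2$ and satisfies
\[
|N_g-P_BN_f|<\tfrac23\eta,\qquad g(\DD)\subset f_R(\DD)\cup B.
\]
The continuous functions $N_{g_r}$ increase to $N_g$. The open sets $\{N_{g_r}>P_BN_f-\eta\}$ therefore increase and cover $\wideC$, so one of them is the whole sphere. Fix such an $r$ with $1/R<r<1$, and put $f_1=g_r$. If $f_R=g\circ\iota$, then
\[
f(z)=f_1\bigl(\iota(z/R)/r\bigr),\qquad z\in\DD.
\]
Thus $f_1$ extends $f$ with loss at most $\eta$.
\end{proof}

\section{The diagonal construction}\label{sec:diagonal}

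From now on, $N$ is a lower semicontinuous marked function that is nonnegative away from $0$ and satisfies (A) or (B) of Theorem~\ref{thm:main}.

Call a piece $f$ \emph{admissible} if $N_f<N$ on $f(\cD)$. Since $N_f$ vanishes elsewhere, this implies $N_f\leq N$ on $\wideC$. The function $\wt N$ is bounded below. Hence $f_0(z)=\delta z$ is admissible for small $\delta>0$, because $\wt N_{f_0}=\log\delta$ on $f_0(\cD)$.

A marked function $w$ is \emph{reachable} from an admissible piece $f$ if, for some disks $B_1,\dots,B_n$,
\[
w=P_{B_n}\cdots P_{B_1}N_f
\qquad\text{and}\qquad
w<N\ \text{ on }\overline{B_1}\cup\dots\cup\overline{B_n}.
\]
We allow $n=0$, in which case $w=N_f$.

\begin{lem}\label{lem:reachable}
If $w$ is reachable from $f$ and $\eta>0$, then some admissible piece $g$ extends $f$ with loss at most $\eta$ and satisfies $|N_g-w|\leq\eta$.
\end{lem}

\begin{proof}
Outside the disks we have $w=N_f$. Thus $N-w>0$ on the compact set $f(\cD)\cup\overline{B_1}\cup\dots\cup\overline{B_n}$. By lower semicontinuity, $N-w$ has a positive lower bound on a neighborhood of this set. Apply Proposition~\ref{prop:refinement} with a sufficiently small error.
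\end{proof}

Fix a countable family of closed disks whose interiors form a base for the topology of $\wideC$. Let $(K_n,c_n)_{n\geq1}$ be a sequence in which every pair consisting of one of these disks and a rational number occurs infinitely often.

Starting from $f_0$, define admissible pieces $f_n$ as follows. If some admissible piece $g$ extends $f_{n-1}$ with loss at most $2^{-n}$ and satisfies
\begin{equation}\label{eq:task}
\wt N_g>c_n\qquad\text{on }K_n,
\end{equation}
choose one and put $f_n=g$. Otherwise put $f_n=f_{n-1}$. In this section and the next, subscripts on $f$ refer to this sequence. The functions $N_{f_n}$ increase, and we write
\[
v=\lim_{n\to\infty}N_{f_n}\leq N.
\]

\begin{prop}\label{prop:limit}
There is a locally univalent meromorphic function $F$ in $\DD$ with $F(0)=0$ and $N_F=v$.
\end{prop}

\begin{proof}
Write $f_{n-1}=f_n\circ\iota_n$ as in the definition of an extension. Along a diagonal subsequence $k\to\infty$, the maps $\iota_k\circ\dots\circ\iota_{n+1}$ converge locally uniformly for each $n$. Their limits $\kappa_n\colon\DD\to\DD$ satisfy
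\[
\kappa_n(0)=0,\qquad |\kappa_n'(0)|\geq\exp(-2^{-n}),\qquad \kappa_{n-1}=\kappa_n\circ\iota_n,
\]
and they are univalent by Hurwitz's theorem. The domains $\Omega_n=\kappa_n(\DD)$ increase, and they exhaust $\DD$ by Lemma~\ref{lem:near-identity}. The formulas $F=f_n\circ\kappa_n^{-1}$ on $\Omega_n$ are compatible and define $F$.

The Green functions $\log(1/|\kappa_n^{-1}|)$ of $\Omega_n$ increase to $\log(1/|z|)$ by the same lemma. Also $|f_n'(0)|\to|F'(0)|$. Summing over each fiber of $F$ and applying monotone convergence gives $N_{f_n}\to N_F$ at every point.
\end{proof}

The diagonal procedure enters the rest of the proof only through the following lemma.

\begin{lem}\label{lem:saturation}
Let $h$ be a continuous marked function on an open set $O$. Suppose that, for every $\eta>0$ and all sufficiently large $n$, some function reachable from $f_n$ is at least $h-\eta$ on $O$. Then $v\geq h$ on $O$.
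\end{lem}

\begin{proof}
Let $a\in O$, and let $c<\wt h(a)$ be rational. Choose a disk $K$ from our family and $\eta>0$ such that $a\in K\subset O$ and $\wt h>c+2\eta$ on $K$. Take a large $n$ with $(K_n,c_n)=(K,c)$. By the hypothesis and Lemma~\ref{lem:reachable}, an extension of $f_{n-1}$ satisfying \eqref{eq:task} is available. Hence $\wt v(a)\geq\wt N_{f_n}(a)>c$.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

Near any point $a$ there is a harmonic marked function $h$ with any prescribed real value $h(a)=c$. We take $h\equiv c$ if $a\neq0$, and $\wt h\equiv c$ if $a=0$.

\begin{lem}\label{lem:qe}
We have $v=N$ q.e.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:necessary} to $F$. If $v=+\infty$ q.e., the assertion follows from $v\leq N$. We may therefore assume that $v$ is bounded and lower semicontinuous, that $v^*$ is subharmonic, and that $v^*=v$ q.e.

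The set $O=\{v^*<N\}$ is open. We claim that $v$ is harmonic there. Given $a\in O$, semicontinuity provides a disk $B\ni a$ and a harmonic marked function $h$ such that $v^*<h<N$ on $\overline B$. Then $P_BN_{f_n}\leq h<N$ on $\overline B$, so $P_BN_{f_n}$ is reachable from $f_n$ for every $n$. These functions increase with $n$. For each fixed $k$, Lemma~\ref{lem:saturation} therefore gives
\[
N_{f_k}\leq P_BN_{f_k}\leq v\qquad\text{in }B.
\]
Letting $k\to\infty$ shows, by Harnack's theorem, that $v$ is harmonic in $B$. This proves the claim, and also that $v^*=v$ on $O$.

Put $Z=\wideC\setminus O$. If $Z$ were polar, then (P2) would make $v^*$ a harmonic marked function on the whole sphere. It would then be harmonic on $\wideC\setminus\{0\}$ and tend to $+\infty$ at $0$, contrary to the minimum principle. Hence $Z$ is nonpolar. Since $N\leq v^*<\infty$ on $Z$, we are in case (A). Let $s$ be the subharmonic marked function that equals $N$ q.e.

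At q.e.\ point $\xi\in Z$,
\[
s(\xi)=N(\xi)\leq v^*(\xi)=v(\xi).
\]
The ordinary function $s-v$ is upper semicontinuous and bounded above on $\wideC$, and it is subharmonic in $O$. Its upper limit is therefore at most zero at q.e.\ point of $\partial O$. Applying (P3) to each component of $O$ gives $s\leq v$ on $O$. Thus $N\leq v$ q.e.\ on $\wideC$, and the opposite inequality holds everywhere.
\end{proof}

It remains to remove the polar set of possible exceptions.

\begin{prop}\label{prop:everywhere}
We have $v(a)=N(a)$ for every $a\in\wideC$.
\end{prop}

\begin{proof}
Fix $a$ and a real number $c<N(a)$. Let $h$ be a harmonic marked function near $a$ with $h(a)=c$. Then $h<N$ near $a$. By Lemma~\ref{lem:qe} and (P4), there is a small disk $B\ni a$ such that
\[
h<N\ \text{ on }\overline B,\qquad v=N\ \text{ at every point of }\partial B.
\]
The continuous functions $N_{f_n}$ increase to $v$. By compactness, $N_{f_n}>h$ on $\partial B$ for all large $n$. Fix such an $n$, and put
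\[
O_n=\{b\in B:N_{f_n}(b)<h(b)\}.
\]
We show that, for every $\eta>0$, some function reachable from $f_n$ is at least $h-\eta$ on $B$. If $O_n$ is empty, take $N_{f_n}$ itself.

Otherwise $O_n\Subset B$, and $N_{f_n}=h$ on $\partial O_n$. Choose disks $B_1,B_2,\dots\Subset O_n$ that cover $O_n$, with each disk repeated infinitely often. Define
\[
w_0=N_{f_n},\qquad w_k=P_{B_k}w_{k-1}.
\]
The functions $w_k$ are continuous and subharmonic, and they increase with $k$. They equal $N_{f_n}$ outside $O_n$. By the maximum principle, $w_k\leq h<N$ on $O_n$. Hence each $w_k$ is reachable from $f_n$.

On each disk of the cover, infinitely many $w_k$ are harmonic. Their limit is therefore harmonic in $O_n$. It lies between $N_{f_n}$ and $h$, which agree on $\partial O_n$, so it equals $h$ on $O_n$. Thus $w_k\uparrow\max\{N_{f_n},h\}$ on $\overline B$. The convergence is uniform by Dini's theorem, and so $w_k\geq h-\eta$ on $B$ for large $k$.

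Lemma~\ref{lem:saturation} now gives $v(a)\geq h(a)=c$. Since $c<N(a)$ was arbitrary, $v(a)=N(a)$.
\end{proof}

\section{Proof of the main theorem and its corollaries}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:necessary}. Conversely, if $N$ satisfies the stated conditions, Propositions~\ref{prop:limit} and~\ref{prop:everywhere} give a locally univalent $F$ with $N_F=N$. Cases (A) and (B) exclude each other, so the assertion about bounded type follows from Proposition~\ref{prop:necessary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inner}]
Put $G(a)=\log^+(1/|a|)$ for $a\neq0$, and $G(0)=0$. This is a continuous subharmonic marked function. Let $\theta$ be inner with $\theta(0)=0$. Evaluate the canonical factorization of $\theta_a$ at the origin, using the first nonzero Taylor coefficient when $a=0$. This gives
\begin{equation}\label{eq:singular}
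\sigma_\theta(a)=G(a)-N_\theta(a),\qquad a\in\DD.
\end{equation}
The necessity of the conditions on $\sigma$ follows from \eqref{eq:singular}, Proposition~\ref{prop:necessary}, and Frostman's theorem.

Conversely, extend $\sigma$ by zero and put $N=G-\sigma$. Then $N\geq0$ away from $0$, and $N=0$ outside $\DD$. It follows that $N$ is lower semicontinuous on $\wideC$ and satisfies (A). Let $\theta$ be the function supplied by Theorem~\ref{thm:main}. It takes no value outside $\DD$.

Choose $a\in\DD\setminus\{0\}$ with $\sigma(a)=0$, and let $b$ be the Blaschke product with the same zeros as $\theta_a$. Then
\[
|b(0)|=e^{-N(a)}=|a|=|\theta_a(0)|.
\]
Since $|\theta_a/b|\leq1$, the maximum principle shows that $\theta_a/b$ is a unimodular constant. Hence $\theta$ is inner, and \eqref{eq:singular} gives $\sigma_\theta=\sigma$.

The exceptional set $\bigcup_n\{\sigma_\theta\geq1/n\}$ is a polar $F_\sigma$ set. The normalization $\theta(0)=0$ is no restriction here, since composition with an automorphism of $\DD$ moves the exceptional set by that automorphism. Conversely, let $E=\bigcup_nE_n$, where each $E_n\subset\DD$ is compact and polar. Choose $0<t_n\leq1/n$ with $t_n\leq\log(1/|a|)$ on $E_n\setminus\{0\}$, and put
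\[
\sigma=\sup_n t_n\mathbf 1_{E_n}.
\]
For $t>0$, the set $\{\sigma\geq t\}$ is a finite union of the $E_n$. Thus $\sigma$ satisfies all three conditions, and $\{\sigma>0\}=E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
First let $f\in H^\infty(\DD)$ be nonconstant with $f(0)=0$, and let $U_f$ be the logarithmic potential of $f_*m$. Put $L_f(a)=N_f(a)+\log|a|$ for $a\neq0$, and $L_f(0)=N_f(0)$.

The measures $(f_r)_*m$ converge weakly to $f_*m$ and are supported in a fixed disk. Their potentials therefore converge to $U_f$ as distributions. By \eqref{eq:jensen}, these potentials also increase to $L_f$. Using (P1) and (P4), we obtain
\begin{equation}\label{eq:potential}
U_f=L_f^*\geq L_f,\qquad U_f=L_f\ \text{ q.e.}
\end{equation}
Conditions (i) and (ii) follow, since $L_f\geq\log|a|$ and $L_f$ is lower semicontinuous and finite. At a point where $U_f=L_f$, the lower semicontinuity of $L_f$ gives that of $U_f$. As $U_f$ is also upper semicontinuous, it is continuous there. This proves (iii).

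Conversely, suppose that $\mu$ satisfies (i)--(iii), and let $L$ be the lower semicontinuous regularization of $U$. Then $L\geq\log|a|$, the value $L(0)$ is finite, and $L=U$ q.e. Near $\infty$, the function $U-\log|a|$ is nonnegative and harmonic, and it vanishes at $\infty$. Hence it vanishes in a neighborhood of $\infty$.

Define $N(a)=L(a)-\log|a|$ on $\CC\setminus\{0\}$, with $N(0)=L(0)$ and $N(\infty)=0$. This marked function satisfies the conditions of Theorem~\ref{thm:main} in case (A). The resulting function $f$ omits a neighborhood of $\infty$, so it is bounded. By \eqref{eq:potential}, $U_f=L=U$ q.e. Taking Laplacians gives $f_*m=\mu$.
\end{proof}

\section{Further remarks}\label{sec:remarks}

Case (B) of Theorem~\ref{thm:main} describes exactly the exceptional sets for functions that are not of bounded type. The $a$-points of $f$ satisfy the Blaschke condition if and only if $N_f(a)<\infty$. For such a function, the set of these values is a polar $F_\sigma$ set by Proposition~\ref{prop:necessary}. Conversely, let $E\subset\wideC$ be the union of an increasing sequence of compact polar sets $E_n$. Put $\wt N(a)=\min\{n\geq1:a\in E_n\}$ on $E$, and $\wt N=+\infty$ elsewhere. This function is lower semicontinuous. Theorem~\ref{thm:main} then gives a locally univalent meromorphic function whose $a$-points satisfy the Blaschke condition precisely when $a\in E$.

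Condition (iii) of Corollary~\ref{cor:measure} does not follow from (i) and (ii). Let $(a_n)$ be dense in $D=\{|a-\tfrac12|<\tfrac14\}$, and let $(\varepsilon_n)$ be positive and summable. Put
\[
s(a)=\max\Bigl\{0,\ \log\frac1{|a|}-\sum_n\varepsilon_n\log\Bigl|\frac{1-\overline{a_n}a}{a-a_n}\Bigr|\Bigr\},\qquad 0<|a|<1,
\]
and $s(a)=0$ for $|a|\geq1$. Then $s+\log|a|$ extends to a subharmonic function on $\CC$ that is harmonic near $0$ and equals $\log|a|$ outside $\DD$. It is therefore the potential of a probability measure satisfying (i) and (ii). If $\sum\varepsilon_n$ is small, then $s>0$ on a subset of $D$ of positive area. Since $s(a_n)=0$, the potential is discontinuous at every point of that subset. By Corollary~\ref{cor:measure}, this measure is not the boundary distribution of a bounded analytic function.

Our construction gives no control on the rate at which $N_{F_r}$ approaches $N$, and none on the regularity of $F$ at $\TT$. In particular, we do not determine which counting functions belong to members of the disk algebra. Nor do we determine which belong to functions that continue meromorphically from a half-plane to $\CC$, as the examples of \cite{HZ26,TCH26} do.

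\begin{thebibliography}{99}

\bibitem{Ahl79}
L.~V. Ahlfors, \emph{Complex Analysis}, 3rd ed., McGraw-Hill, New York, 1979.

\bibitem{Bis93}
C.~J. Bishop, An indestructible Blaschke product in the little Bloch space, \emph{Publ. Mat.} \textbf{37} (1993), 95--109.

\bibitem{Bis05}
C.~J. Bishop, Orthogonal functions in $H^\infty$, \emph{Pacific J. Math.} \textbf{220} (2005), 1--31.

\bibitem{BS92}
S.~Bu and W.~Schachermayer, Approximation of Jensen measures by image measures under holomorphic functions and applications, \emph{Trans. Amer. Math. Soc.} \textbf{331} (1992), 585--608.

\bibitem{Fro35}
O.~Frostman, Potentiel d'\'equilibre et capacit\'e des ensembles avec quelques applications \`a la th\'eorie des fonctions, \emph{Medd. Lunds Univ. Mat. Sem.} \textbf{3} (1935), 1--118.

\bibitem{HZ26}
Y.~He and T.~Zhang, A counterexample to Nevanlinna's century-old half-plane problem, arXiv:2608.24829, 2026.

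\bibitem{Lit25}
J.~E. Littlewood, On inequalities in the theory of functions, \emph{Proc. London Math. Soc.} (2) \textbf{23} (1925), 481--519.

\bibitem{MP76}
R.~McLaughlin and G.~Piranian, The exceptional set of an inner function, \emph{\"Osterreich. Akad. Wiss. Math.-Naturwiss. Kl. S.-B. II} \textbf{185} (1976), 51--54.

\bibitem{Nev70}
R.~Nevanlinna, \emph{Analytic Functions}, Springer, Berlin, 1970.

\bibitem{Pol93}
E.~A. Poletsky, Holomorphic currents, \emph{Indiana Univ. Math. J.} \textbf{42} (1993), 85--144.

\bibitem{Ran95}
T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, Cambridge, 1995.

\bibitem{Ros08}
W.~T. Ross, Indestructible Blaschke products, in \emph{Banach Spaces of Analytic Functions}, Contemp. Math. \textbf{454}, Amer. Math. Soc., Providence, RI, 2008, 119--134.

\bibitem{Rud67}
W.~Rudin, A generalization of a theorem of Frostman, \emph{Math. Scand.} \textbf{21} (1967), 136--143.

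\bibitem{Ste88}
K.~Stephenson, Construction of an inner function in the little Bloch space, \emph{Trans. Amer. Math. Soc.} \textbf{308} (1988), 713--720.

\bibitem{Sun03}
C.~Sundberg, Measures induced by analytic functions and a problem of Walter Rudin, \emph{J. Amer. Math. Soc.} \textbf{16} (2003), 69--90.

\bibitem{TCH26}
Q.~Tang, B.~Cui, W.~He, T.~Hu, Y.~Li, K.~Wang, and Z.~Yu, Three omitted values and non-Blaschke point divisors in half-planes, arXiv:2608.26062, 2026.

\end{thebibliography}

\end{document}
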